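\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\g}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fX}{\mathfrak X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}

\title{A sharp bound for the number of wildly ramified cohomological cusp forms on $GL_2$ over CM fields}
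\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field of degree $d$ with a complex place. We count the cohomological cusp forms on $PGL_2/F$ of fixed level and weight at most $X$ whose components above one split prime are sufficiently ramified principal series. We prove that their number is $O(X^{d+\epsilon})$. For every CM field this exponent is sharp, and the trivial bound is $X^{3d/2}$.
\end{abstract}

\maketitle

\section{Introduction}

This article determines the exponent of growth, in the weight aspect, of a family of cohomological cusp forms over an arbitrary CM field. Let $F$ be a number field of degree $d$. For a tuple $k=(k_\tau)$ of nonnegative integers indexed by the embeddings $\tau:F\to\C$, put $V_k=\bigotimes_\tau (\mathrm{Sym}^{2k_\tau}\otimes\det^{-k_\tau})$. A cuspidal automorphic representation $\pi$ of $PGL_2(\A_F)$ is cohomological of weight $k$ if $H^*(\g,K;\pi_\infty\otimes V_k)\neq0$.

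Fix a prime $p\ge5$ that splits completely in $F$. We call $\pi$ \emph{wild at $p$} if, for each $\mathfrak p|p$, the component $\pi_{\mathfrak p}$ is a principal series induced from a pair $(\chi,\chi^{-1})$ in which $\chi$ has conductor at least $\mathfrak p^4$. Fix an ideal $\mathfrak n$. Let $\cA(X)$ be the set of cuspidal $\pi$ that are wild at $p$, have conductor dividing $\mathfrak n$, and are cohomological of a weight with $\max k_\tau\le X$. Implied constants may depend on $F$, $p$ and $\mathfrak n$.

\begin{theorem}\label{mainCM}
Let $F$ be a CM field, and suppose that $p^8|\mathfrak n$. As $X\to\infty$,
\[
X^d\ll|\cA(X)|\ll_\epsilon X^{d+\epsilon}.
\]
\end{theorem}

The lower bound comes from base change. The upper bound holds for a larger class of fields.

\begin{theorem}\label{main}
If $F$ has a complex place, then $|\cA(X)|\ll_\epsilon X^{d+\epsilon}$.
\end{theorem}

Let $F^+$ be the maximal totally real subfield of $F$, and let $m=[F^+:\Q]$. By purity and Galois conjugation, the weight $k_\tau$ of a cusp form depends only on $\tau|_{F^+}$. There are thus about $X^m$ possible weights, and the trivial bound of $O(\dim V_k)$ forms in each gives $|\cA(X)|\ll X^{d+m}$. Theorem \ref{main} saves $X^{m-\epsilon}$. For a CM field, it implies that in almost every weight the number of forms is at most $(\dim V_k)^{1/2+\epsilon}$.

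The condition at $p$ has positive Plancherel measure, so it does not affect the order of the trivial bound. It is often automatic. Suppose that $\psi$ is a Hecke character of odd order, and that for some $N\ge4$ each $\mathfrak p|p$ divides both the conductor of $\psi$ and the level exactly $N$ times. Then every cusp form on $GL_2$ with that level and nebentypus $\psi$ becomes wild at $p$ after twisting by $\psi^{-1/2}$.

The forms we count are tempered but not square integrable at the complex places, and the trace formula has given only logarithmic savings for them \cite{FGT}. Calegari and Emerton \cite{CE} used completed cohomology to obtain a power saving in the level aspect. Marshall \cite{Ma1} carried this over to the weight aspect, saving the power $1/3-\epsilon$ of the weight for $GL_2$, and later $4/27-\epsilon$ for $GL_3/\Q$ \cite{Ma2}. For $GL_2$, Hu \cite{Hu} raised the exponent to $1/2-\epsilon$ and Fu \cite{Fu} raised it to $1$. Fu's theorem gives $|\cA(X)|\ll X^{d+m-1}$, which is sharp when $F$ is imaginary quadratic.

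These results rest on the fact that completed homology has positive codimension over the Iwasawa algebra, which can save only one power of the weight. The codimension is conjectured to equal the number of complex places \cite{CE2}, but this is a nonabelian analogue of Leopoldt's conjecture. Theorem \ref{main} saves arbitrarily many powers without any further information about the codimension.

Two limitations should be stated. Unlike the results above, ours is summed over the weight and has a hypothesis at $p$, and we do not know how to remove either condition. The method is also specific to $GL_2$, and does not settle the conjecture of linear growth for $GL_3/\Q$ discussed in \cite{Ma2}.

The proof follows the strategy of Pila and Zannier \cite{PZ}. We show that the weights and $U_p$-slopes of our forms are integer points on a $p$-adic analytic set, and then bound the dimensions of the algebraic subsets of that set. Unlikely intersections were previously applied to single Hida families by Calegari and Mazur \cite{CM} and Serban \cite{Se}. Our treatment of the slope was suggested by the regular behaviour of slopes for wild nebentypus, and the role of the Atkin--Lehner relation in it, in work of Liu, Wan and Xiao \cite{LWX}. We follow Hu in using the results of Pa\v{s}k\={u}nas, and Fu in using those of Ardakov and Wadsley.

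\subsection{Proof of Theorem \ref{mainCM} assuming Theorem \ref{main}}

Here $d=2m$. Fix a character $\chi$ of $\Z_p^\times$ of conductor $p^4$. Consider the cohomological cuspidal representations of $PGL_2(\A_{F^+})$ that are unramified outside $p$ and are principal series of type $(\chi,\chi^{-1})$ above $p$. By the dimension formula \cite{Sh}, there are $\gg\prod(2k_\tau+1)$ of them in weight $k$ once all $k_\tau$ are large. This gives $\gg X^{2m}$ of weight at most $X$. Only $O(X^m)$ of these are induced from Hecke characters of $F$. The base changes of the others lie in $\cA(X)$, and base change is at most two to one.

\section{Proof of Theorem \ref{main}}

This section proves Theorem \ref{main}, apart from a statement about local Galois representations, Proposition \ref{limit}, whose proof occupies Section \ref{families}.

\subsection{Notation}

We fix $\C\simeq\overline\Q_p$, which identifies the embeddings of $F$ with the set $P$ of places above $p$. The coefficient field $L$ is a finite extension of $\Q_p$, enlarged when necessary, and $\val(p)=1$. Points of rigid spaces are classical points.

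Let $G=PGL_2(\Q_p)$, with upper and lower unipotent elements $u(x)$ and $\bar u(y)$. Let $\xi=\mathrm{diag}(p,1)$ and $T_0=\mathrm{diag}(\Z_p^\times,1)$. The Lie algebra has the usual basis $e,f,h$, where $h=\mathrm{diag}(1,0)$, so that $[h,e]=e$, $[h,f]=-f$ and $[e,f]=2h$. The Casimir element is $\Omega=h^2+h+fe$.

Let $\chi$ be a character of $\Z_p^\times$ of conductor $p^N$, where always $N\ge4$. It extends, trivially on the unipotent factors, to a character of
\[
K_\chi=u(p^2\Z_p)\,T_0\,\bar u(p^{N-2}\Z_p).
\]
On the $\chi$-eigenspace of $K_\chi$ in a smooth representation we have the operators
\begin{equation}\label{smooth}
A=\xi\sum_{x\in p\Z/p^2\Z}u(x),\qquad A'=\xi^{-1}\sum_{y\in p^{N-3}\Z/p^{N-2}\Z}\bar u(y).
\end{equation}
They satisfy $A'A=p$. Indeed, $A'A$ is the sum of $\bar u(py)u(x)$, which acts on the eigenspace as $\chi(1+pxy)^{-2}u(x)$, and the sum over $y$ kills the terms with $x\neq0$.

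For $k\ge0$, put $W(k,\chi)=\mathrm{Sym}^{2k}\otimes\det^{-k}\otimes\chi$. If $\Pi$ is a Banach representation of $G$, then $\Hom_{K_\chi}(W(k,\chi),\Pi)$ is the $\chi$-eigenspace in a smooth representation, and we let $U=p^kA$ act on it. This is a Hecke operator, so it also acts on $H^i(K_\chi,\Pi\otimes W(k,\chi)^*)$.

Let $\cW$ and $\cT=\cW\times\Gm$ be the rigid spaces of characters of $\Z_p^\times$ and $\Q_p^\times$. We write $\delta\in\cT$ as $(\theta,\alpha)$, where $\alpha=\delta(p)$. Its \emph{weight} is $\theta'(1)$ and its \emph{slope} is $\val(\alpha)$. We call $\delta$ \emph{classical} if $\theta=z^k\chi$ with $k$ and $\chi$ as above, and $0<\val(\alpha)<2k+1$.

Every representation $\rho$ of $G_{\Q_p}$ below has dimension two, and its determinant is the cyclotomic character $\omega(z)=z|z|$, which has Sen weight $1$. We call $\delta$ a \emph{parameter} of $\rho$ if the $(\varphi,\Gamma)$-module of rank one attached to $\delta\omega$ has a nonzero map to $D_{\rm rig}(\rho)$. Parameters have nonnegative slope, because $D_{\rm rig}(\rho)$ is \'etale. In a family, being a parameter is a Zariski closed condition, because $(\varphi,\Gamma)$-cohomology is computed by a perfect complex \cite[\S4.4]{KPX}.

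\subsection{Outline of proof}

The local input is the following. It restricts the limits of trianguline families whose slopes tend to infinity.

\begin{prop}\label{limit}
Let $C\Subset C'$ be connected smooth affinoid curves over $L$. Let $\theta:C'\to\cW$ be \'etale, with weight $\kappa$. For $\nu=1,2,\ldots,\infty$, let $\rho_\nu$ be a family of absolutely irreducible representations on $C'$ with Sen weights $\kappa+1$ and $-\kappa$. Assume that:
\begin{enumerate}[(a)]
\item $\tr\rho_\nu(g)\to\tr\rho_\infty(g)$ in $\mathcal O(C')$ for every $g\in G_{\Q_p}$;
\item there are a disc $C_0\subset C$ and units $\alpha_\nu\in\mathcal O(C_0)$, tending to $0$, such that $(\theta,\alpha_\nu)$ is a parameter of $\rho_\nu$ throughout $C_0$ for each finite $\nu$.
\end{enumerate}
Then at a point of $C$ where $\theta=z^k$, the representation $\rho_\infty$ has no parameter $(z^k,\alpha)$ with $\val(\alpha)<k$.
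\end{prop}

The argument has five steps.

\begin{enumerate}[(i)]
\item Let $S$ be the set of places at which $\pi$ is ordinary. Then $\pi$ gives a locally algebraic vector in a Banach representation $\Pi$, the $S$-ordinary completed cohomology.

\item For $\tau\notin S$, let $k_\tau-j_\tau$ be the integer part of a slope of $\pi$. Because $\pi$ is wild, the integer point $(k,j)$ lies on a fixed subanalytic set $\cN$, and boundedly many $\pi$ give the same point.

\item By the $p$-adic Pila--Wilkie theorem, it suffices to exclude algebraic subsets of $\cN$ of dimension greater than $d$. Such a subset contains a surface on which the weight and the slope at some place $\sigma$ are coordinates, and the other slopes are constant.

\item This surface lifts to a piece of a global rigid surface $Z$, because cohomology completed at $\sigma$ alone is torsion. The slope at $\sigma$ therefore extends to an analytic function on $Z$.

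\item The level curves of this function are trianguline, and can be followed to weights with trivial nebentypus at $\sigma$. Curves of large slope accumulate on a curve of fixed slope, which contradicts Proposition \ref{limit}.
\end{enumerate}

\subsection{Banach space representations}\label{banach}

Fix $S\subset P$. Put $G_\tau=\Q_p^\times$ for $\tau\in S$ and $G_\tau=G$ otherwise. Let $\Pi$ be an admissible unitary Banach representation of $\prod G_\tau$. Its reduction is locally admissible for each factor and meets finitely many blocks. We use the following parts of the $p$-adic Langlands correspondence.

\begin{enumerate}
\item\label{centre} For $\tau\notin S$, let $R_\tau$ be the product of the pseudodeformation rings of these blocks. It acts functorially on $\Pi$. The blocks are anti-equivalent to compact modules over a finite $R_\tau$-algebra \cite{Pa}, \cite[Theorems 1.2 and 1.3]{PT}. For $\tau\in S$, let $R_\tau$ be the corresponding deformation ring of characters, and put $R=\widehat\bigotimes R_\tau$. Applying these functors in turn gives an exact faithful functor from such representations $\Pi$ to finite $R[1/p]$-modules.

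\item\label{irred} Let $x_\tau$ be a point of $R_\tau$ corresponding to an absolutely irreducible $\rho$. There is a unique irreducible Banach representation $\Pi(\rho)$ killed by $x_\tau$ \cite{Pa,CDP}. By the equivalence in (\ref{centre}), the eigenspace $\Pi[x_\tau]$ contains $\Pi(\rho)$ if it is nonzero. If $\rho$ has Sen weights $\kappa+1$ and $-\kappa$, then $\Omega$ acts on $\Pi(\rho)^{\rm an}$ by $\kappa(\kappa+1)$ \cite{Do}.

\item\label{alg} Let $\delta=(z^k\chi,\alpha)$ be classical, and let $\Pi'$ be an absolutely irreducible admissible unitary representation of $G$. Then $\alpha$ is an eigenvalue of $U$ on $\Hom_{K_\chi}(W(k,\chi),\Pi')$ if and only if $\Pi'=\Pi(\rho)$ for an absolutely irreducible $\rho$ with parameter $\delta$ \cite{BB,CDP}.
\end{enumerate}

We say that a system of eigenvalues for commuting endomorphisms of $\Pi$ \emph{occurs} if it has an eigenvector after enlarging $L$. By (\ref{centre}), this means that it lies in the support of the associated finite module. In particular, the points of $\fX=(\operatorname{Spf}R)^{\rm rig}$ that occur in $\Pi$ form a Zariski closed subset. For $x\in\fX$ and $\tau\notin S$, we write $\rho_{x,\tau}$ for the semisimple representation attached to $x_\tau$.

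Let $J\subset P$, and choose $k_\tau$ and $\chi_\tau$ for $\tau\in J$. If $\tau\notin S$, put $K_\tau=K_{\chi_\tau}$ and $W_\tau=W(k_\tau,\chi_\tau)$. If $\tau\in S$, put $K_\tau=\Z_p^\times$ and $W_\tau=z^{k_\tau}\chi_\tau$. Let $K_J$ and $W_J$ be the products over $J$. Then
\[
H^i_J(\Pi)=H^i(K_J,\Pi\otimes W_J^*)
\]
is an admissible unitary representation of $\prod_{\tau\notin J}G_\tau$.

\begin{lemma}\label{support}
Let $\T$ be a commutative algebra of endomorphisms of $\Pi$, let $\lambda$ be a character of $\T$, and let $x\in\fX$. Let $\delta_\tau=(z^{k_\tau}\chi_\tau,\alpha_\tau)$ be classical for $\tau\in J\setminus S$. The following are equivalent.
\begin{enumerate}[(a)]
\item The system $(\lambda,x,(\alpha_\tau))$ for $\T$, $R$ and the $U_\tau$ occurs in $H^i_J(\Pi)$ for some $i$.
\item The system $(\lambda,x)$ occurs in $\Pi$, the character $x_\tau$ extends $W_\tau$ for $\tau\in J\cap S$, and $\rho_{x,\tau}$ is absolutely irreducible with parameter $\delta_\tau$ for $\tau\in J\setminus S$.
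\item The system $(\lambda,x,(\alpha_\tau))$ occurs in $H^0_J(\Pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (a). If $(\lambda,x)$ did not occur in $\Pi$, some element of $\T\otimes R$ not vanishing at $(\lambda,x)$ would kill $\Pi$, and hence $H^i_J(\Pi)$. The assertion for $\tau\in S$ holds because $K_\tau$ acts trivially on $H^i_J(\Pi)$.

Let $\tau\in J\setminus S$, and let $W^\circ$ be the standard lattice in $W_\tau$. Work in the category of locally admissible torsion representations of $G$. Let $I$ be the sum of the injective envelopes of the irreducible objects in our blocks. It is injective for $K_\tau$ by \cite[Corollary 3.10]{EP}. An element of $R_\tau[U_\tau]$ that kills $\Hom_{K_\tau}(W^\circ,I)$ therefore kills $\operatorname{Ext}^*_{K_\tau}(W^\circ,-)$ on these blocks. By the Hochschild--Serre spectral sequence, a power of it kills $H^i_J(\Pi)$.

By (\ref{centre}), the part of $I$ killed by the radical of $R_\tau$ has finite length. The dual of $\Hom_{K_\tau}(W^\circ,I)$ is thus finite over $R_\tau$, and we have shown that $(x_\tau,\alpha_\tau)$ is in its support. So $\alpha_\tau$ occurs in $\Hom_{K_\tau}(W_\tau,\Pi')$, where $\Pi'$ is the finite length Banach representation attached to $I[x_\tau]$. Applying (\ref{alg}) to a constituent of $\Pi'$ proves (b).

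To deduce (c) from (b), start with the eigenspace of $(\lambda,x)$ and apply (\ref{irred}) and (\ref{alg}) at each $\tau\in J\setminus S$ in turn. Finally, (c) trivially implies (a).
\end{proof}

\begin{lemma}\label{torsion}
Let $H$ be an admissible unitary representation of $G$ whose dual is a torsion Iwasawa module, and let $\kappa\in\Z$. Only countably many absolutely irreducible $\rho$ with Sen weights $\kappa+1$ and $-\kappa$ occur in $H$.
\end{lemma}

\begin{proof}
Let $\Lambda_n$ be the Iwasawa algebra of $\exp(p^{n+1}\mathfrak{sl}_2(\Z_p))$. Let $D_n$ be the quotient of the affinoid enveloping algebra of $p^n\mathfrak{sl}_2(\Z_p)$ by $\Omega-\kappa(\kappa+1)$, and put $M_n=D_n\otimes_{\Lambda_n}H^*$. If $\rho$ occurs, then $H$ contains $\Pi(\rho)$, which has nonzero analytic vectors. By (\ref{irred}), the maximal ideal $x$ attached to $\rho$ then satisfies $M_n/xM_n\ne0$ for all large $n$. By the Chinese remainder theorem, it suffices to show that $M_n$ cannot surject onto direct sums of arbitrarily many nonzero modules.

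The ring $D_n$ is a Noetherian domain whose graded ring is the coordinate ring of the nilpotent cone. The map $\Lambda_n\to D_n$ is injective, because $\Lambda_n$ acts faithfully on affinoid Verma modules \cite{AW2}. Hence $M_n$ is torsion, and its characteristic variety \cite[\S3]{AW1} has dimension at most one. The multiplicity of $M_n$ bounds the number of infinite dimensional summands in a quotient. Each finite dimensional summand surjects onto the unique finite dimensional simple $D_n$-module $V$, so there are at most $\dim\Hom(M_n,V)<\infty$ of these.
\end{proof}

\subsection{Completed cohomology}\label{completed}

Fix a neat tame level $K^p$ under which every $\pi\in\cA(X)$ has invariants, and let $\T$ be the Hecke algebra at the unramified places. Write $Y(K_p)$ for the locally symmetric space of $PGL_2/F$ of level $K^pK_p$. Define
\[
\Pi^q=\Big(\varprojlim_s\varinjlim_{K_p}H^q(Y(K_p),\mathcal O_L/p^s)^{S\text{-ord}}\Big)[1/p],\qquad \Pi=\bigoplus_q\Pi^q.
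\]
Here $K_p$ shrinks to the identity outside $S$. At the places of $S$ it runs over the groups of type $\Gamma_1(p^b)$, and we take the ordinary part there. Each $\Pi^q$ is an admissible unitary representation of $\prod G_\tau$. For $J\supset S$ there is a Hecke equivariant spectral sequence
\begin{equation}\label{spectral}
E_2^{i,q}=H^i_J(\Pi^q)\Longrightarrow H^{i+q}(J).
\end{equation}
Its abutment is the $S$-ordinary part of the cohomology with coefficients in $\bigotimes_{\tau\in J}W(k_\tau,\chi_\tau)^*$, taken at finite level in $J$ and completed at $P\setminus J$. This is the Hochschild--Serre spectral sequence of \cite[\S2.1]{E1}, combined at the places of $S$ with Hida's independence of level and weight (see \cite{Hi} and \cite[\S5.2]{ACC}).

When $J=P$, the abutment is classical cohomology. When $J=P\setminus\{\sigma\}$, its dual is a torsion Iwasawa module for $G_\sigma$. This is proved in \cite[Theorem 3.4 and its proof]{CE}, and is our only use of the assumption that $F$ has a complex place.

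Let $\pi\in\cA(X)$. At each $\tau$, the two orderings of the inducing characters give two eigenvalues of $U_\tau$. Their slopes are nonnegative and have sum $2k_\tau+1$. Let $S$ be the set of $\tau$ at which one slope is zero. Choose that ordering for $\tau\in S$, and either ordering elsewhere. This gives characters $\chi_\tau$ for all $\tau$, and classical characters $(z^{k_\tau}\chi_\tau,\alpha_\tau)$ for $\tau\notin S$. There are finitely many possibilities for $S$ and $(\chi_\tau)$, and we fix one.

By (\ref{spectral}), the Hecke eigenvalues of $\pi$, together with the $\alpha_\tau$, occur in some $H^i_P(\Pi)$. Extend them to a system of eigenvalues for $R$. Lemma \ref{support} then gives
\begin{equation}\label{vector}
\text{an eigenvector for $\T$, $R$ and the $U_\tau$ in $\Hom_{K_P}(W_P,\Pi)$, with the eigenvalues of $\pi$.}
\end{equation}
By strong multiplicity one, distinct $\pi$ have distinct eigenvalues for $\T$.

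\begin{lemma}\label{countable}
Fix $\sigma\notin S$ and $\kappa\in\Z$, and let $k_\tau$ and $\chi_\tau$ be arbitrary for $\tau\neq\sigma$. Only countably many $x$ occurring in $\Pi$ satisfy the following conditions.
\begin{enumerate}[(a)]
\item For $\tau\in S$, the character $x_\tau$ extends $z^{k_\tau}\chi_\tau$.
\item For $\tau\notin S\cup\{\sigma\}$, the representation $\rho_{x,\tau}$ is absolutely irreducible and has a classical parameter $(z^{k_\tau}\chi_\tau,\alpha_\tau)$.
\item The representation $\rho_{x,\sigma}$ is absolutely irreducible with Sen weights $\kappa+1$ and $-\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J=P\setminus\{\sigma\}$. By Lemma \ref{support}, the system $(x,(\alpha_\tau))$ occurs in $H^0_J(\Pi)$. The module attached to this representation is finite over $R_\sigma[1/p]$, so $x_\sigma$ determines $x$ up to finitely many possibilities.

The ring $R_\sigma$ and the $U_\tau$ act on the spectral sequence (\ref{spectral}). Choose $q$ minimal such that $(x_\sigma,(\alpha_\tau))$ occurs in some $E_2^{i,q}$. By Lemma \ref{support} it occurs in $E_2^{0,q}$, and by minimality it survives to $E_\infty^{0,q}$. So $x_\sigma$ occurs in $H^q(J)$, and Lemma \ref{torsion} applies.
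\end{proof}

\subsection{Interpolating the slope}\label{slope}

Let $\fu$ be the $\Z_p$-subalgebra of the enveloping algebra generated by the $e_\tau,f_\tau,h_\tau$, where only $h_\tau$ is present for $\tau\in S$. Let $K^1$ be the pro-$p$ Sylow subgroup of $K_P$, and put $\chi=\prod\chi_\tau$. Define $B$ to be the Banach space of locally analytic $v\in\Pi$ such that
\[
\|v\|_B=\sup_{w\in\fu}\|wv\|<\infty\qquad\text{and}\qquad gv=\chi(g)\exp(\log g)v\quad(g\in K^1).
\]
Here $\exp$ denotes the exponential series in the Lie algebra action. The space $B$ is stable under $\fu$ and $R$.

Let $\tau\notin S$, and omit it from the notation. Define $A,A':B\to\Pi$ by (\ref{smooth}), with $u(x)$ and $\bar u(y)$ replaced by $u(x)\exp(-xe)$ and $\bar u(y)\exp(-yf)$. The series converge because $x,y\in p\Z_p$. This is where we need $N\ge4$. These modified operators commute with the Lie algebra. Hence $A$ and $A'$ have norm at most $1$, and
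\begin{equation}\label{commute}
Ae=p\,eA,\qquad Af=p^{-1}fA,\qquad A'e=p^{-1}eA',\qquad A'f=p\,fA'.
\end{equation}

Choose topological generators $r_i$ of $R$, and use them as coordinates on $\fX$. Let $\cD$ be the affinoid of tuples $s=(\kappa,j,c,x)$, where $\kappa_\tau$ ($\tau\in P$) and $j_\tau$ ($\tau\notin S$) lie in fixed discs of radius $|p|$ with integer centres, $|p|\le|c_\tau|\le1$ for $\tau\notin S$, and $|x_i|\le1$. Fix a character of $\mu_{p-1}^P\subset K_P$. A \emph{solution} at $s$ is a vector $v\in B\otimes L(s)$ that transforms by this character and satisfies $r_iv=x_iv$ for all $i$, $h_\tau v=\kappa_\tau v$ for $\tau\in S$, and
\begin{equation}\label{system}
h_\tau v=j_\tau v,\quad\Omega_\tau v=\kappa_\tau(\kappa_\tau+1)v,\quad A_\tau v=c_\tau v,\quad A'_\tau v=pc_\tau^{-1}v\qquad(\tau\notin S).
\end{equation}

Each $\pi$ gives a solution. Put $\kappa=k$ and $j_\tau=k_\tau-\lfloor\val(\alpha_\tau)\rfloor$, and evaluate (\ref{vector}) on the vector of weight $j$ in $W_P$. On locally algebraic vectors, the modified unipotent operators act through the smooth factor. As $A'A=p$ there, (\ref{system}) holds with $c_\tau=p^{j_\tau-k_\tau}\alpha_\tau$. Finitely many choices of the discs and the character account for all $\pi$, and we fix one.

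\begin{lemma}\label{analytic}
The space of solutions has bounded dimension on $\cD$. The points at which it is nonzero form a Zariski closed subset $\widetilde\cN\subset\cD$.
\end{lemma}

\begin{proof}
For $a\in\Z^{P\setminus S}$, let $E_a$ be the product over $\tau$ of $e_\tau^{a_\tau}$ or $f_\tau^{-a_\tau}$, according to the sign of $a_\tau$. Then $\fu$ is spanned by the $E_aQ$, where $Q$ is a monomial in the $h_\tau$ and $\Omega_\tau$. Choose finitely many generators $\ell_i$ of $\Pi^*$ over the Iwasawa algebra of $K^1$. The norm of $\Pi$ is equivalent to $\sup_{i,g\in K^1}|\ell_i(gv)|$. By the definition of $B$, it follows that
\[
\iota:B\to\ell^\infty,\qquad v\mapsto(\ell_i(E_aQv))_{i,a,Q}
\]
is a closed embedding. As $L$ is discretely valued, it has a continuous left inverse $\iota'$.

Let $v$ be a solution at $s$. Then $Q$ acts on $v$ by a scalar $Q(s)$. Put $|a|=\max|a_\tau|$, and choose $\tau$ attaining the maximum. By (\ref{commute}) and (\ref{system}),
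\[
E_av=p^{|a|}c_\tau^{-1}A_\tau E_av\quad(a_\tau<0),\qquad E_av=p^{|a|-1}c_\tau A'_\tau E_av\quad(a_\tau>0).
\]
The operators on the right have norm at most $|p|^{|a|-1}$ from $B$ to $\Pi$. Substitute them into the coordinates of $\iota(v)$ with $|a|>a_0$. This gives
\[
\iota(v)=\Theta_1(s)\ell(v)+\Theta_2(s)v,\qquad\text{where }\ell(v)=(\ell_i(E_av))_{i,|a|\le a_0}\in L(s)^r.
\]
Here $\Theta_1$ and $\Theta_2$ are analytic operator valued functions on $\cD$, and $\|\Theta_2\|\ll|p|^{a_0}$.

Take $a_0$ so large that $\|\iota'\Theta_2\|<1$, and put $\Theta=(1-\iota'\Theta_2)^{-1}\iota'\Theta_1$. Every solution satisfies $v=\Theta(s)\ell(v)$. So $\ell$ identifies the solutions with the vectors $w\in L(s)^r$ such that $\Theta(s)w$ is a solution and $\ell(\Theta(s)w)=w$. After applying continuous functionals, these conditions become linear equations in $w$ with coefficients in $\mathcal O(\cD)$. Both assertions follow.
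\end{proof}

We next relate solutions to parameters. For $\tau\notin S$, put
\[
n_\tau^+=\kappa_\tau-j_\tau,\qquad n_\tau^-=\kappa_\tau+j_\tau,\qquad c_\tau^+=c_\tau,\qquad c_\tau^-=p/c_\tau.
\]

\begin{lemma}\label{highest}
Let $v\ne0$ be a solution at $s$. Fix $\tau\notin S$ and a sign, and suppose that $n=n_\tau^\pm$ is a nonnegative integer with $n+\val(c_\tau^\pm)>0$.
\begin{enumerate}[(a)]
\item If $2\kappa_\tau\notin\{0,\ldots,n-1\}$, then $v$ generates a nonzero vector that is fixed by $u(p^b\Z_p)$ for some $b$, and on which $T_0$ and the Hecke operator of $\xi$ act by a character $\delta_\tau=(\theta_\tau,p^nc_\tau^\pm)$ of weight $\kappa_\tau$. The character $\theta_\tau$ is analytic in $\kappa_\tau$, and otherwise depends only on the sign and on $n$ modulo $p-1$.
\item If $\kappa_\tau\in\Z$, $n\le2\kappa_\tau$ and $n+\val(c^\pm_\tau)<2\kappa_\tau+1$, then $v$ is locally algebraic at $\tau$, and $\rho_{x,\tau}$ is absolutely irreducible with classical parameter $\delta_\tau$.
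\end{enumerate}
\end{lemma}

\begin{proof}
Take the plus sign and omit $\tau$. The vector $w=e^{n+1}v$ is killed by $f$, because $fe=\Omega-h^2-h$ vanishes in weight $\kappa$. The exponentials in $A'$ therefore act trivially on $w$, so $\|A'w\|\le\|w\|$ by unitarity. But $A'w=p^{-n}c^{-1}w$, and so $w=0$. Moreover,
\[
f^ne^nv=n!\,2\kappa(2\kappa-1)\cdots(2\kappa-n+1)\,v.
\]
Thus $e^nv$ is the vector required in (a). For the minus sign, exchange $(e,A)$ with $(f,A')$ and apply the Weyl element to $f^nv$.

In (b), the first paragraph applies to both signs. So $v$ generates a finite dimensional representation of the Lie algebra, of highest weight $\kappa$. Hence $(x,\delta_\tau(p))$ occurs in $H^0_{\{\tau\}}(\Pi)$ for the type determined by $\theta_\tau$. (For the minus sign, one first translates by a power of $\xi$.) Now apply Lemma \ref{support}.
\end{proof}

Let $s=(k,j,c,x)$ come from some $\pi$. By Lemma \ref{highest}(b), all solutions at points with the same $k$, $j$ and $\val(c)$ lie in one finite dimensional space of locally algebraic vectors. There are therefore finitely many such points, and $s$ is isolated in its fibre over $(k,j)$.

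The number of isolated points in the fibres of a morphism of affinoids is bounded \cite{Ba}. Applying this to the Galois conjugates of $s$, we see that $s$ has bounded degree over $L$. We may therefore enlarge $L$ so that all these points are $L$-rational. Then $\val(c)$ takes finitely many values, and we fix one, say $\gamma=(\gamma_\tau)$.

Let $\cN$ be the set of $\Z_p$-points $(\kappa,j)$ that lift to a point of $\widetilde\cN(L)$ with $\val(c)=\gamma$. It is subanalytic in the sense of \cite{DD}. Call an integer point $(k,j)\in\cN$ \emph{good} if all $k_\tau\ge0$, and
\[
|j_\tau|\le k_\tau,\qquad 0<k_\tau-j_\tau+\gamma_\tau<2k_\tau+1\qquad(\tau\notin S).
\]
Each $\pi$ gives a good point of height at most $X$. Boundedly many $s$ lie over this point, and the solutions attached to distinct $\pi$ are linearly independent. By Lemma \ref{analytic}, it therefore suffices to show that there are $O(X^{d+\epsilon})$ good points of height at most $X$.

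\subsection{Algebraic surfaces in $\cN$}

Choose a sign at each $\tau\notin S$, and write $n_\tau=n_\tau^\pm$.

\begin{prop}\label{surface}
Let $y=(k,j)$ be a good point and let $\sigma\notin S$. Let $\Sigma$ be a smooth affine algebraic surface over $\Q_p$ in $(\kappa,j)$-space that passes through $y$. Suppose that $n_\tau$ is constant on $\Sigma$ for $\tau\notin S\cup\{\sigma\}$, and that $(\kappa_\sigma,n_\sigma):\Sigma\to\A^2$ is \'etale. Then $\cN$ contains no neighbourhood of $y$ in $\Sigma(\Q_p)$.
\end{prop}

\begin{proof}
Suppose that it does, and put $J'=P\setminus(S\cup\{\sigma\})$.

\emph{Step 1: a local surface.} There are finitely many points of $\widetilde\cN$ over $y$ with $\val(c)=\gamma$. Near each of them, the preimage of $\Sigma$ is finite over a neighbourhood of $y$. As $\widetilde\cN(L)$ is compact, one of these pieces has dimension two. We obtain an integral affinoid $\cS\subset\widetilde\cN$ that is finite and surjective over a small bidisc around $y$ in $\Sigma$, and a point $s_0\in\cS$ over $y$. We have $\val(c)=\gamma$ on $\cS$.

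At $s_0$, the $\rho_{x,\tau}$ are absolutely irreducible. Choose a finite \'etale cover $\fX'$ of a principal open neighbourhood of $x(s_0)$ in $\fX$, over which they extend to families of absolutely irreducible representations. After shrinking $\cS$ and enlarging $L$, we may lift $\cS$ to $\fX'$.

For $\tau\in J'$, Lemma \ref{highest} defines a character $\delta_\tau$ on $\cS$. The points where $\kappa_\tau$ is an integer $\ge k_\tau$ are Zariski dense, whether or not $\kappa_\tau$ is constant. So $\delta_\tau$ is a parameter of $\rho_{x,\tau}$ throughout $\cS$.

Let $I$ be the set of positive integers congruent to $n_\sigma(y)$ modulo $p-1$. For $i\in I$, the lemma gives a character $(\theta,p^ic_\sigma^\pm)$ on the curve $n_\sigma=i$, where $\theta:\cS\to\cW$ has weight $\kappa_\sigma$ and does not depend on $i$. The points where $\kappa_\sigma$ is a large integer are Zariski dense in this curve. It follows that
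\begin{equation}\label{level}
(\theta,p^ic_\sigma^\pm)\text{ is a parameter of $\rho_{x,\sigma}$ on the curve }n_\sigma=i\qquad(i\in I).
\end{equation}
It also follows that $\rho_{x,\sigma}$ has Sen weights $\kappa_\sigma+1$ and $-\kappa_\sigma$ throughout $\cS$.

\emph{Step 2: a global surface.} Let $\cZ$ be the reduced closed analytic subspace of $\fX'\times\cW\times\cT^{J'}\times\Sigma^{\rm an}$ consisting of the points $(x,\theta,(\delta_\tau),(\kappa,j))$ such that:
\begin{itemize}
\item $x$ occurs in $\Pi$, and $x_\tau$ has weight $\kappa_\tau$ for $\tau\in S$;
\item $\delta_\tau$ is a parameter of $\rho_{x,\tau}$ of weight $\kappa_\tau$ for $\tau\in J'$;
\item $\theta$ has weight $\kappa_\sigma$, and $\rho_{x,\sigma}$ has Sen weights $\kappa_\sigma+1$ and $-\kappa_\sigma$.
\end{itemize}
Step 1 gives a map $\cS\to\cZ$ over $\Sigma$.

Consider the fibre of $\cZ$ over $y$, near the image of $s_0$. The weight map $\cW\to\A^1$ is \'etale, so the restrictions of all our characters to $\Z_p^\times$ are locally constant there. So are their slopes. By Lemma \ref{countable}, only countably many $x$ appear. For each $x$ there are at most two choices of each $\delta_\tau$, by Lemma \ref{unique} below. Hence the fibre has dimension zero at this point.

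It follows that $\cS$ maps to an irreducible component $Z$ of $\cZ$ of dimension two. Choose a nonzero function on $Z$ that vanishes wherever $Z\to\Sigma$ is not \'etale, and let $Z^\circ$ be its nonvanishing locus. This is a smooth Stein surface with \'etale coordinates $(\kappa_\sigma,n_\sigma)$.

By Zariski density, there is a point $s_1\in\cS$ with $n_\sigma=i_0\in I$ and with $\kappa_\sigma$ an integer $\ge i_0$, at which $\cS$ maps to $Z^\circ$ by a local isomorphism. We identify a bidisc around $s_1$ with its image. Let $Z_1$ be the connected component of the curve $n_\sigma=i_0$ in $Z^\circ$ that contains $s_1$.

\emph{Step 3: $Z_1$ has a point $z_1$ at which $\theta=z^b$ for an integer $b$, and $\rho_{x,\sigma}$ has a parameter $(\theta,\alpha)$ with $\val(\alpha)<b$.}

Let $E\subset\fX\times\cT^P$ be the set of systems of eigenvalues in the Jacquet module of $\Pi^{\rm an}$, with the Hecke operators normalized as sums of translates. It is a closed analytic subset, finite over $\cT^P$ \cite[Proposition 4.2.36]{E2}. By unitarity, $|\delta_\tau(p)|\le1$ on $E$. By Lemma \ref{highest}(a), applied at all $\tau\notin S$, a disc $\Delta$ around $s_1$ in $Z_1$ maps to $E$.

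Let $\Sigma_1$ be the component of the algebraic curve $n_\sigma=i_0$ in $\Sigma$ under $s_1$. Let $\widehat\Sigma_1$ be the connected component of $\cW^P\times_{\A^P}\Sigma_1^{\rm an}$ that contains the image of $\Delta$. The map $\kappa_\sigma:\Sigma_1\to\A^1$ is finite \'etale away from finitely many points. Over any affinoid, $\cW\to\A^1$ is a disjoint union of finite \'etale covers. Hence the image of $\theta:\widehat\Sigma_1\to\cW$ contains a component of $\cW$ with a discrete set removed. We may therefore choose a connected affinoid $C_1\subset\widehat\Sigma_1$ that meets the image of $\Delta$ and has infinitely many points with $\theta\in z^\Z$.

Let $E_0$ be an irreducible component of $E\times_{\cW^P}\widehat\Sigma_1$ containing the image of $\Delta$. Map it to $\widehat\Sigma_1\times\A^1$ using the function $\prod_\tau\delta_\tau(p)^{-1}$. Since $|\delta_\tau(p)|\le1$ for every $\tau$, this map is finite and its image avoids the open unit disc. The image is thus a closed curve. By Lemma \ref{fredholm} below, $E_0$ covers all but finitely many points of $C_1$.

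So $E_0$ has a point with $\theta\in z^\Z$. As $\theta$ is not constant, every neighbourhood of it contains points with the same slopes and with $\theta=z^b$, where $b$ is arbitrarily large.

Let $E_0'$ be an irreducible component of $E_0\times_\fX\fX'$ containing the image of $\Delta$. It covers $E_0$ apart from a discrete set. Zariski closed conditions that hold on $\Delta$ hold on $E_0'$. Therefore $E_0'$ maps to $Z$, and $\delta_\sigma$ is a parameter of $\rho_{x,\sigma}$ on $E_0'$. After removing another discrete set, $E_0'$ is still connected and maps to $Z^\circ$, hence to $Z_1$. This proves the claim.

\emph{Step 4: conclusion.} As $Z^\circ$ is Stein, there are connected affinoids $C\Subset C'\subset Z_1$ such that $C$ contains $s_1$ and $z_1$. The vector field $\partial/\partial n_\sigma$ is a bounded derivation on any affinoid of $Z^\circ$. For small $t$, its exponential gives a map $\Phi_t:C'\to Z^\circ$. This map preserves $\kappa_\sigma$ and $\theta$, increases $n_\sigma$ by $t$, and tends to the inclusion as $t\to0$.

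For large $\nu$, let $\rho_\nu$ be the pullback of $\rho_{x,\sigma}$ by $\Phi_t$ with $t=(p-1)p^\nu$. Let $\rho_\infty$ be its restriction to $C'$. Condition (a) of Proposition \ref{limit} holds. Condition (b) holds on a small disc around $s_1$, by (\ref{level}) with $i=i_0+(p-1)p^\nu$. The conclusion of that proposition at $z_1$ contradicts Step 3.
\end{proof}

\subsection{Counting integer points}

We use the following form of the theorem of Pila and Wilkie \cite{PW}, due to Cluckers, Comte and Loeser \cite[Proposition 4.1.5]{CCL}. Given a subanalytic family of subsets of $\Q_p^r$ of dimension less than $r$, the integer points of height at most $X$ in each member lie on $O_\epsilon(X^\epsilon)$ hypersurfaces of degree $O_\epsilon(1)$, uniformly in the family.

We claim that an irreducible variety $V$ over $\overline\Q_p$ in $(\kappa,j)$-space, of degree at most $D$, contains $O_{D,\epsilon}(X^{d+\epsilon})$ good points of height at most $X$. Taking $V$ to be the whole space then proves Theorem \ref{main}. We use induction on $r=\dim V$. If $r\le d$, the claim is the trivial bound for integer points.

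Suppose that $r>d$. Choose the signs so that the span $\Lambda$ of the differentials $dn_\tau$, over the function field of $V$, has the largest possible dimension. The $dn_\tau$ and $d\kappa_\tau$ span the cotangent space, and $\dim\Lambda\le d-|S|$. So there is $\sigma\notin S$ with $d\kappa_\sigma\notin\Lambda$. If $dn_\sigma$ lay in the span of the other $dn_\tau$, then replacing $n_\sigma$ by $2\kappa_\sigma-n_\sigma$ would enlarge $\Lambda$. Hence $d\kappa_\sigma$ and $dn_\sigma$ are independent modulo the other $dn_\tau$.

We may therefore choose $r$ of the coordinates $\kappa_\tau,n_\tau$ that define a generically \'etale map $V\to\A^r$, and that include $\kappa_\sigma$, $n_\sigma$ and a maximal independent subset of the other $n_\tau$. Let $V'$ be a proper subvariety of degree $O_D(1)$ outside which this map is \'etale. If $V$ is not defined over $\Q_p$, we may also require that $V'$ contains all its $\Q_p$-points. The points of $V'$ are counted by induction.

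Let $y$ be a good point of $V\setminus V'$. Fixing all the chosen coordinates except $\kappa_\sigma$ and $n_\sigma$ gives a surface through $y$ as in Proposition \ref{surface}. So $y$ is not an interior point of $\cN\cap(V\setminus V')(\Q_p)$ in $V(\Q_p)$. The points of this set that are not interior form a subanalytic set of dimension less than $r$. These sets lie in a subanalytic family as $V$ varies with bounded degree.

Apply the theorem above to their images in $\Q_p^r$. The good points of height at most $X$ in $V\setminus V'$ then lie on $O_{D,\epsilon}(X^\epsilon)$ proper subvarieties of $V$ of degree $O_{D,\epsilon}(1)$. The induction hypothesis proves the claim.

\section{Families of trianguline representations}\label{families}

It remains to prove Proposition \ref{limit}, together with the two lemmas quoted in the proof of Proposition \ref{surface}. We first extend $\alpha_\nu$ to all of $C'$, and show that the extension has no zeros. Its slope is then large and constant near any given point of $C$. This lets us find crystalline points to which a theorem of Berger, Li and Zhu applies.

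\subsection{Lemmas on parameters}

\begin{lemma}\label{unique}
A representation $\rho$ has at most two parameters $(\theta,\alpha)$ with given $\theta$. It has at most one if the weight $\kappa$ of $\theta$ satisfies $2\kappa\notin\Z$.
\end{lemma}

\begin{proof}
Extend $\theta$ by $\theta(p)=1$, and let $D=D_{\rm rig}(\rho\otimes(\theta\omega)^{-1})$. The possible $\alpha$ are the eigenvalues of $\varphi$ on $D^\Gamma$. Linearly independent invariants remain independent over the fraction field of the Robba ring, so $\dim D^\Gamma\le2$. If equality holds, then $\det D$ has a nonzero invariant, and its Sen weight $-2\kappa-1$ is an integer.
\end{proof}

\begin{lemma}\label{fredholm}
Let $C$ be a connected smooth affinoid curve, and let $Y$ be the coordinate on $\A^1$. Let $H\subset C\times\A^1$ be a nonempty reduced closed subspace of pure dimension one on which $|Y|\ge1$. Then the image of $H$ omits only finitely many points of $C$. If all but countably many fibres have at most one point, then $H$ is defined by $\alpha Y=1$ for some $\alpha\in\mathcal O(C)$ with $|\alpha|\le1$.
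\end{lemma}

\begin{proof}
The ideal of $H$ is invertible, and trivial along $Y=0$. As $\Pic(C\times\A^1)=\Pic(C)$ \cite{KST}, it is generated by an entire function $1+\sum_{i\ge1}a_iY^i$. The fibre over a point is empty only if all $a_i$ vanish there, which proves the first assertion.

All but countably many fibres are reduced. An entire function with at most one zero, counted with multiplicity, has degree at most one. In the second case we therefore have $a_i=0$ for $i\ge2$.
\end{proof}

The next lemma is a local form of the properness of the eigencurve, a theorem of Diao and Liu \cite{DL}. We give a direct proof of the form we need.

\begin{lemma}\label{proper}
Let $\Delta$ be a closed disc, and let $\theta:\Delta\to\cW$ be \'etale, with weight $\kappa$. Let $\rho$ be a family on $\Delta$ with Sen weights $\kappa+1$ and $-\kappa$. Suppose that $0\ne\alpha\in\mathcal O(\Delta)$, and that $(\theta,\alpha)$ is a parameter wherever $\alpha\neq0$. Then $\alpha$ has no zeros.
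\end{lemma}

\begin{proof}
Suppose that $\alpha$ has a zero. After shrinking, we may assume that $\Delta=\{|z|\le1\}$, that $\kappa$ is an affine function of $z$, and that $\alpha$ is a unit times $z^m$ with $m\ge1$.

Let $D$ be the $(\varphi,\Gamma)$-module of $\rho\otimes(\theta\omega)^{-1}$. Write $T$ for the variable of the Robba ring, and $t=\log(1+T)$. By \cite{BC}, $D$ comes from a finite projective module over the bounded functions on $\Delta\times\{r_0\le|T|<1\}$, for $r_0$ close to $1$. Realize this module as a summand of a free module. Put $r_l=r_0^{1/p^l}$, and let $|w|_{\eta,l}$ be the largest Gauss norm of a coordinate of $w$ at $|z|=\eta$, $|T|=r_l$. There is a constant $b$, independent of $\eta$ and $l$, such that
\begin{equation}\label{frob}
b^{-1}|w|_{\eta,l}\le|\varphi w|_{\eta,l+1}\le b|w|_{\eta,l}.
\end{equation}

On the punctured disc, $D^{\Gamma=1,\varphi=\alpha}$ is a coherent sheaf of positive rank \cite[\S4.4]{KPX}. It therefore has a nonzero global section $w$. The relation $w=\alpha\psi(w)$ shows that $w$ is defined on all of $r_0\le|T|<1$.

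Choose a $p$-power root of unity $\zeta$ with $r_0<|\zeta-1|\le r_1$. Expand $w=\sum w_it^i$ at $T=\zeta-1$, using a basis of the completion of $D$ over $\mathcal O(\Delta)[[t]]$. The Lie algebra of $\Gamma$ acts by $t\,d/dt+\sum M_it^i$, where $M_0$ has eigenvalues $0$ and $-2\kappa-1$. Hence
\[
(i+M_0)w_i=-\sum_{i'<i}M_{i-i'}w_{i'},\qquad\det(i+M_0)=i(i-2\kappa-1).
\]
So $w_0\ne0$. It is the product of a generator of $\ker M_0$ over $\Delta$ and a function $g$ on the punctured disc. Put $w'=w/g$. Its coefficient $w'_i$ is meromorphic on $\Delta$, with at most simple poles, and these lie where $2\kappa+1\in\{1,\ldots,i\}$.

We claim that $w'$ has very few poles. Suppose that it has one along $z=z_1\ne0$. Its leading coefficient there is a nonzero element of $D_{z_1}^{\Gamma=1,\varphi=\alpha}$. This element has a nonzero expansion at $\zeta-1$, so the pole is simple. The constant term of the expansion vanishes, so the element is $t^{k_1}$ times a generator of a saturated submodule, with $k_1\ge1$. The Sen weight and slope of that submodule give
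\[
k_1=2\kappa(z_1)+1,\qquad k_1\le\val(\alpha(z_1))=m\val(z_1)+O(1).
\]
If another pole gives an integer $k_2>k_1$, it follows that $\val(k_2-k_1)\ge k_1/m-O(1)$. Thus $k_2\gg p^{k_1/m}$, and only $O(\log\log M)$ poles have $k_1\le M$.

Fix $\eta<1$ with $\eta^{-m}\ge2b^2$. Let $l$ be large and put $M=p^{2l}$. Let $Q$ be $z$ times the product of $z-z_1$ over the poles with $k_1\le M$, so that $\deg Q=O(\log l)$. Put $y=Qw'$. For large $l$ this is analytic over $\eta\le|z|\le1$, and $\varphi y=\alpha y$. By (\ref{frob}),
\begin{equation}\label{growth}
|y|_{\eta,l}/|y|_{1,l}\gg\eta^{\deg Q}\,2^l\longrightarrow\infty.
\end{equation}

Write the coordinates of $y$ as $y^++y^-$, where $y^-$ contains the negative powers of $z$. The first $M$ Taylor coefficients of $y$ at $\zeta-1$ are analytic on $\Delta$, so $y^-$ vanishes to order $M$ there. The logarithm of its Gauss norm is a convex function of $\log|T|$, whose slope jumps by at least $M$ at $|T|=|\zeta-1|$. Compare its value at $r_l$ with the chord between $r_0$ and $r_{l+1}$. For some $b'>0$ independent of $l$, this gives
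\[
|y^-|_{\eta,l}\le e^{-b'Mp^{-l}}\max(|y|_{\eta,0},|y|_{\eta,l+1})\le e^{-b'p^l+O(l)}|y|_{\eta,l},
\]
where we used (\ref{frob}) again. For large $l$ we obtain $|y|_{\eta,l}=|y^+|_{\eta,l}\le|y|_{1,l}$, contradicting (\ref{growth}).
\end{proof}

\subsection{Proof of Proposition \ref{limit}}

We recall two facts. Let $V_{2k+2,a}$ be the crystalline representation of \cite{BLZ}, with Hodge--Tate weights $0$ and $2k+1$ and trace of Frobenius $a$. First, suppose that $\rho$ is irreducible with Sen weights $k+1$ and $-k$, and has a parameter $(z^k,\alpha)$ with $\val(\alpha)<k$. The classification of trianguline representations \cite{Co} gives
\begin{equation}\label{cris}
\rho\otimes\omega^k\simeq V_{2k+2,a},\qquad\val(a)=\val(\alpha).
\end{equation}
(The semistable noncrystalline case has slope exactly $k$.)

Second, put $m_k=\lfloor2k/(p-1)\rfloor$. If $\val(a)>m_k$, then $V_{2k+2,a}$ and $V_{2k+2,0}$ have lattices that are congruent modulo $a/p^{m_k}$ \cite[Remark 4.1.2]{BLZ}. The representation $V_{2k+2,0}$ is induced from $G_{\Q_{p^2}}$. Hence
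\begin{equation}\label{blz}
\val(\tr V_{2k+2,a}(g))\ge\val(a)-m_k\qquad(g\notin G_{\Q_{p^2}}).
\end{equation}

For finite $\nu$, the pairs consisting of a point of $C'$ and a value $\alpha$ such that $(\theta,\alpha)$ is a parameter of $\rho_\nu$ form a closed analytic subset of $C'\times\Gm$. Take the irreducible component containing the graph of $\alpha_\nu$. By Lemma \ref{unique} it is a curve, and all but countably many of its fibres have at most one point. Apply Lemma \ref{fredholm} with $Y=\alpha^{-1}$. We find that $\alpha_\nu$ extends to a function on $C'$ bounded by $1$, which gives a parameter wherever it is nonzero. By Lemma \ref{proper}, it has no zeros.

Since $C\Subset C'$, the sequence $\alpha_\nu$ is relatively compact in $\mathcal O(C)$. Any limit vanishes on $C_0$, and hence on $C$. So $\alpha_\nu\to0$ on $C$.

Let $z_\infty\in C$ be a point where $\theta=z^k$, and choose a small disc around it on which $\kappa$ is a coordinate. As $\alpha_\nu$ is a unit, it has a constant valuation $s_\nu$ on this disc, and $s_\nu\to\infty$. Choose integers $k_\nu\equiv k\pmod{p-1}$ with $k_\nu\to k$ in $\Z_p$ and $k_\nu/s_\nu\to3/2$ in $\mathbb R$. For large $\nu$ there is a point $z_\nu$ of the disc with $\theta=z^{k_\nu}$, and $z_\nu\to z_\infty$.

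We have $s_\nu<k_\nu$, and $m_{k_\nu}\le k_\nu/2$ because $p\ge5$. By (\ref{cris}) and (\ref{blz}), for $g\notin G_{\Q_{p^2}}$ the trace of $\rho_\nu(g)$ at $z_\nu$ has valuation at least $s_\nu-k_\nu/2$, which tends to infinity. So $\tr\rho_\infty(g)$ vanishes at $z_\infty$ for all such $g$.

The specialization of $\rho_\infty$ at $z_\infty$ is therefore isomorphic to its twist by the unramified quadratic character. If it had a parameter $(z^k,\alpha)$ with $\val(\alpha)<k$, then (\ref{cris}) would hold with $a\neq0$, while this isomorphism would give $a=-a$. This contradiction proves the proposition. \qed

\end{document}
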